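# Counting the models of the E(n)-local stable homotopy category

Claude

*Autonomous unpublished manuscript*

**Abstract.** A model of the $E(n)$-local stable homotopy category is a presentable stable $\infty$-category with the same triangulated homotopy category. At large primes two models are known: $E(n)$-local spectra and Franke's category of quasi-periodic comodules. We show that for $n\ge 1$ and $2p>(n+1)^2$ there are exactly $2^{\aleph_0}$ models, and that Franke's is the only algebraic one. This covers the $K$-local category at every odd prime.

## 1. Introduction

By Schwede's rigidity theorem [Sch], the triangulated stable homotopy category determines the $\infty$-category of spectra. One can ask the same of its chromatic localizations. Let $\mathrm{Sp}_n$ be the $\infty$-category of $E(n)$-local spectra at a prime $p$. A *model* is a presentable stable $\infty$-category $\mathcal C$ admitting a triangulated equivalence $h\mathcal C\simeq h\mathrm{Sp}_n$. It is *algebraic* if it admits a $\mathbb Z$-linear structure, that is, if it comes from a dg category.

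For $n=1$ and $p=2$, Roitzheim [Roi07] proved that there is only one model. At large primes the situation is different. Work of Bousfield [Bou], Franke [Fra] and Patchkoria [Pat] led to the following result, in which $\mathcal D^{per}$ is Franke's category of quasi-periodic comodules.

**Theorem** (Pstrągowski [Pst], Patchkoria–Pstrągowski [PP]). *If $k=2p-2-n^2-n$ is positive, then the homotopy $k$-categories of $\mathrm{Sp}_n$ and $\mathcal D^{per}$ are equivalent.*

This gives a second model, and it leaves two questions, studied at height one by Barnes and Roitzheim [BR, Roi15]. Is Franke's category the only algebraic model? How many models are there in all? On the first question, Roitzheim [Roi15] proved uniqueness at height one among algebraic models that retain some monoidal information. As far as we know, no third model has been found at any height.

We answer both questions at all heights, for $p$ large. The first answer is Theorem 3.3.

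**Theorem A.** *Let $n\geq1$ and $2p>(n+1)^2$. Every algebraic model of $h\mathrm{Sp}_n$ is equivalent to $\mathcal D^{per}$.*

The second is Theorem 6.7.

**Theorem B.** *Let $n\ge1$ and $2p>(n+1)^2$. Up to equivalence, $h\mathrm{Sp}_n$ has exactly $2^{\aleph_0}$ models.*

For $n\le4$ the hypothesis allows the same primes as the theorem quoted above.

Our starting point is Heard's computation of the Picard group of $\mathcal D^{per}$ [Hea], which builds on work of Barthel–Schlank–Stapleton [BSS]. There, descent along the Hopf algebroid $(E_0,E_0E)$ confines all obstructions below a vanishing line, and sparseness pushes them above it. We apply this mechanism to Hochschild cohomology in place of the Picard spectrum. Theorem A follows quickly.

The same vanishing lets us lift algebraic deformations from $\mathbb Z$ to the sphere. We deform the periodicity algebra underlying $\mathcal D^{per}$ over a polynomial ring, and lift the deformation. We then substitute classes from the topological Hochschild cohomology of $\mathbb Z$ for the variables. Homotopy groups do not see this substitution. Its effect at height one is to multiply the constant $q$ in the relation $\psi v=qv\psi$, between an Adams operation and the periodicity class, by a unit built from these classes. A trace argument recovers the classes that were used.

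Several tools are borrowed. Computing Hochschild cohomology on injective objects is due to Lowen–Van den Bergh [LV]. Intrinsic formality goes back to Kadeishvili; see [RW]. Topological Hochschild cohomology is used to distinguish ring spectra with equal homotopy in [DS]. Shearing and even cell structures come from [Lur, ABM].

## 2. Models and injective comodules

We first explain how to build a model from a single ring spectrum.

**2.1. Convention.** Fix $n\ge1$ and a prime $p$ with $2p>(n+1)^2$. Put $N=2p-2$ and $d=n^2+n$. Then
$$p>n+1,\qquad N\ge d+n,\qquad N\ge d+2 .$$
Everything is $p$-local, and we write $\mathbb Z$ and $\mathbb S$ for $\mathbb Z_{(p)}$ and $\mathbb S_{(p)}$. A ring spectrum is an $\mathbb E_1$-ring. Hochschild cohomology is always derived.

**2.2. Notation.** Let $E$ be the Landweber exact theory with
$$E_*=\mathbb Z[u_1,\dots,u_{n-1}][v^{\pm1}],\qquad |u_i|=0,\quad |v|=N,$$
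where $v_i\mapsto u_iv^{(p^i-1)/(p-1)}$, with $u_n=1$ and $u_i=0$ for $i>n$. Let $\Gamma=E_0E$, let $\mathcal A$ be the category of $\Gamma$-comodules, and let $L=E_N\in\mathcal A$. We write $\varphi^*\colon\mathcal A\to \mathrm{Mod}_{E_0}$ for the forgetful functor and $\varphi_*$ for its right adjoint.

The category $\mathcal A_*$ of graded $E_*E$-comodules is a product of $N$ shifted copies of $\mathcal A$. Here $M\in\mathcal A$ corresponds to $M_*=\bigoplus_w M\otimes L^w$. In the notation of [Hea], Franke's category is $\mathcal D^{per}=\mathcal D^{(L,N)}(\mathcal A)$. It consists of the modules in $\mathcal D(\mathcal A)$ over the periodicity algebra $\bigoplus_w L^w[Nw]$.

The next result records the descent properties that hold because $p>n+1$. See [Pst, §2] for (a), and [BSS, §5] and [BH, §4] for (b).

**2.3. Theorem.**

(a) *Every object of $\mathcal A$ has injective dimension at most $d$.*

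(b) *The Hopf algebroid $(E_0,\Gamma)$ is descendable, and $\mathcal D(\mathcal A)$ is compactly generated by the dualizable comodules.*

**2.4. Definition.** Let $H\colon\mathcal C\to\mathcal A_*$ be a homological functor on a stable $\infty$-category, taking suspension to shift. It is *adapted* if every injective $J$ is isomorphic to $H\tilde J$ for an object $\tilde J$ such that $[Y,\tilde J]\to\mathrm{Hom}(HY,J)$ is bijective for all $Y$.

This condition involves only the triangulated category $h\mathcal C$. The functor $E_*$ on $\mathrm{Sp}_n$ is conservative and adapted. We use the following case of Franke's algebraicity conjecture [PP, Theorem 7.56].

**2.5. Theorem** (Patchkoria–Pstrągowski). *If an idempotent complete stable $\infty$-category $\mathcal C$ has a conservative adapted homology theory with values in $\mathcal A_*$, then there is an equivalence $h_{N-d}\mathcal C\simeq h_{N-d}\mathcal D^{per}$ compatible with homology.*

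As $N-d\ge2$, the resulting equivalence of homotopy categories is triangulated by Lemma A.1. In particular, $\mathcal D^{per}$ is an algebraic model.

**2.6. Notation.** Let $\kappa$ be an infinite cardinal. Let $J$ be the sum of $\kappa$ copies of each indecomposable injective $E_0$-module, and put $I=\varphi_*J$. This is an injective comodule of cardinality $\kappa$, and every comodule of cardinality at most $\kappa$ embeds in it. Since $L$ is free over $E_0$, we have $I\otimes L\cong I$.

The graded endomorphism ring of $I_*$ is
$$\Lambda=\bigoplus_w\Lambda_w,\qquad \Lambda_w=\mathrm{Hom}_{\mathcal A}(I,I\otimes L^w).$$
We say that $\Lambda_w$ has *weight* $w$ and degree $Nw$. Since $\Lambda_1$ contains a unit, $\Lambda$ is a skew Laurent ring over $\Lambda_0$. A *form* of $\Lambda$ is a ring spectrum $R$ with an isomorphism $\pi_*R\cong\Lambda$.

**2.7. Remark.** The graded comodules of cardinality at most $\kappa$ form an abelian category with enough injectives. These injectives are the summands of finite sums of shifts of $I_*$. Hence $\mathrm{Hom}(-,I_*)_*$ is an exact anti-equivalence from this category to the finitely presented graded $\Lambda$-modules. In particular, $\Lambda$ is graded coherent.

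**2.8. Proposition.** *Let $\kappa$ be the inaccessible cardinal bounding the small sets, and let $R$ be a form of $\Lambda$, taken in the next universe. There is a model $\mathcal C_R\subset\mathrm{Perf}(R)$ with the following property. If $e\in\Lambda_0$ is an idempotent with $eI$ small, then $eR$ lies in $\mathcal C_R$ and corresponds to the $E$-local spectrum with homology $(eI)_*$.*

*Proof.* For $Y\in\mathrm{Perf}(R)$, the $\Lambda$-module $[Y,R]_*$ is finitely presented. By Remark 2.7 it has the form $\mathrm{Hom}(HY,I_*)_*$, and this defines a conservative homological functor $H$. It is adapted, with the injectives lifted by summands of sums of shifts of $R$.

Let $\mathcal C_R$ consist of the objects $Y$ with $HY$ small. Small comodules have small injective hulls, so $H\colon\mathcal C_R\to\mathcal A_*$ is again conservative and adapted. Theorem 2.5, applied to $\mathcal C_R$ and to $\mathrm{Sp}_n$, gives a triangulated equivalence $h\mathcal C_R\simeq h\mathrm{Sp}_n$ compatible with homology. Thus $h\mathcal C_R$ is locally small, has small coproducts, and has a compact generator. It follows that $\mathcal C_R$ is presentable [HA, §1.4.4]. ∎

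## 3. Descent for Hochschild cohomology

In this section we bound the Hochschild cohomology of $\Lambda_0$ by descent along $\Gamma$, and deduce Theorem A.

**3.1. Proposition.** *For every $\kappa$ and $w$, we have $HH^j(\Lambda_0/\mathbb Z,\Lambda_w)=0$ when $j\ge d+n$. In particular, this holds when $j\ge N$.*

*Proof.* For a comodule $M$, let $T(M)$ be the complex of $\mathbb Z$-linear natural transformations $\mathrm{id}\to M\otimes-$ of endofunctors of $\mathcal D(\mathcal A)$.

By Theorem 2.3, the thick subcategory generated by $I$ contains all compact objects. The identity functor is therefore left Kan extended from it, and $T(M)$ can be computed there. Since $I$ and $I\otimes L^w$ are injective, this subcategory is $\mathrm{Perf}(\Lambda_0)$ and
$$H^*T(L^w)\cong HH^*(\Lambda_0/\mathbb Z,\Lambda_w).$$

The comodule $L^w$ has a resolution of length $d$ by summands of comodules $\varphi_*J'$, with $J'$ an injective $E_0$-module. It therefore suffices to show that $H^jT(\varphi_*J')=0$ for $j\ge n$.

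By the projection formula and adjunction, $T(\varphi_*J')$ is the complex of natural transformations $\varphi^*\to J'\otimes\varphi^*$. The category $\mathcal D(\mathcal A)$ is generated by compact dualizable objects and has compact unit. So colimit-preserving $\mathbb Z$-linear functors $\mathcal D(\mathcal A)\to\mathcal D(E_0)$ correspond to $E_0$-modules $M$ in $\mathcal D(\mathcal A)$, by $M\mapsto R\mathrm{Hom}(E_0,M\otimes-)$. Our two functors correspond to $\varphi_*E_0$ and $\varphi_*J'$. Using the adjunction again, we get
$$T(\varphi_*J')\simeq R\mathrm{Hom}_{E_0\otimes E_0}(\Gamma,J')\simeq \mathrm{Hom}_{E_0}\big(\Gamma\otimes^{\mathbb L}_{E_0\otimes E_0}E_0,\ J'\big).$$
As $E_0$ is polynomial on $n-1$ generators, its Koszul resolution over $E_0\otimes E_0$ has length $n-1$. The claim follows. ∎

**3.2. Proposition.** *Any two forms of $\Lambda$ that are $\mathbb Z$-algebras are related by an equivalence of $\mathbb Z$-algebras inducing the identity on $\Lambda$.*

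*Proof.* Let $R$ be such a form. The Postnikov tower of $\tau_{\ge0}R$ is a tower of square-zero extensions [HA, §7.4.1]. The obstructions to lifting the identity of $\Lambda_0$ to a $\mathbb Z$-algebra map $\Lambda_0\to\tau_{\ge0}R$ lie in the groups $HH^{Nw+2}(\Lambda_0,\Lambda_w)$ for $w\ge1$. These vanish by Proposition 3.1, so we may choose a lift.

We next lift the identity of $\Lambda_1$ to a map of $\Lambda_0$-bimodules $\Sigma^N\Lambda_1\to\tau_{\ge N}R$. Since $\Lambda_1$ is an invertible bimodule, the obstructions lie in
$$\mathrm{Ext}^{Nw+1}(\Lambda_1,\Lambda_{w+1})\cong HH^{Nw+1}(\Lambda_0,\Lambda_w)=0,\qquad w\ge1 .$$

The induced map from the tensor algebra $T_{\Lambda_0}(\Sigma^N\Lambda_1)$ to $\tau_{\ge0}R$ is an isomorphism on homotopy. Finally, $R$ is the Ore localization of $\tau_{\ge0}R$ at any unit of $\Lambda$ of weight one [HA, §7.2.3]. This description does not depend on $R$. ∎

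**3.3. Theorem.** *Any two algebraic models are equivalent as $\mathbb Z$-linear $\infty$-categories.*

*Proof.* Take $\kappa=\aleph_0$, and let $\mathcal C$ be an algebraic model. Transport from $h\mathrm{Sp}_n$ the homology theory $H=E_*$, the lift $\tilde I$ of $I_*$, and the compact generator $X=L_n\mathbb S$. Then $\mathrm{End}(\tilde I)$ is a form of $\Lambda$ and a $\mathbb Z$-algebra. The comodule $HX$ is countable, so $X$ has a finite Adams resolution by summands of shifts of $\tilde I$. Hence $X\in\mathrm{thick}(\tilde I)$.

Let $\mathcal C'$ be a second algebraic model, with corresponding objects $\tilde I'$ and $X'$. Proposition 3.2 gives a $\mathbb Z$-linear equivalence $F\colon\mathrm{thick}(\tilde I)\simeq\mathrm{thick}(\tilde I')$ that is the identity on $\Lambda$. By Remark 2.7, $HFX\cong E_*$ as comodules.

This isomorphism survives the Adams spectral sequence for $[X',FX]_*$. Indeed, $\mathrm{Ext}^{r,r-1}(E_*,E_*)=0$ for $r\ge2$, by sparseness and the bound $d<N$. Thus $FX\simeq X'$, and so $\mathrm{End}(X)\simeq\mathrm{End}(X')$ as $\mathbb Z$-algebras. The categories $\mathcal C$ and $\mathcal C'$ are the module categories of these algebras [HA, Theorem 7.1.2.1]. ∎

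## 4. Deforming the periodicity algebra

We now construct a purely algebraic deformation of $\Lambda$. It comes from the fact that $v_1^{p^a}$ is invariant modulo $p^{a+1}$. From here on, $\kappa$ is as in Proposition 2.8.

**4.1. Notation.** For $a\ge2$, put $m_a=p^a$ and let $s_a$ be a variable of weight $-m_a$. We write $\mathbf s^\mu$ for a monomial in these variables, and $-|\mu|$ for its weight. There are finitely many monomials of each weight. For a commutative ring $B$ and a variable $y$ of weight one, put
$$B\{y\}=\bigoplus_w\prod_\mu B\,y^{w+|\mu|}\mathbf s^\mu .$$
Let $F^j$ consist of the series involving only powers $y^i$ with $i\ge j$.

Suppose that $B$ is torsion-free and $u\in B$. In $B_{\mathbb Q}\{v\}$, the equation
$$v=y\prod_a\big(1+s_au^{m_a}y^{m_a}\big)^{-1/m_a}$$
has a unique solution $y=y(v,u)$ of weight one in $v(1+F^1)$. It determines a subring $B\{y\}\subset B_{\mathbb Q}\{v\}$.

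**4.2. Lemma.** *Let $b\in B^\times$ and $u,u'\in B$ satisfy $bu'\equiv u \pmod p$, and put $y=y(v,u)$. Then $y(bv,u')=byh$, where $h\in1+pF^1B\{y\}$. Moreover,*
$$h=1+\sum_a\frac{(bu')^{m_a}-u^{m_a}}{m_a}\,s_ay^{m_a}+(\text{terms of degree}\ge2\text{ in }\mathbf s).$$

*Proof.* Comparing the two defining equations gives
$$h=\prod_a\left(1+s_ay^{m_a}\,\frac{(bu'h)^{m_a}-u^{m_a}}{1+s_au^{m_a}y^{m_a}}\right)^{1/m_a}.$$
Modulo $F^{j+1}$, the right side depends only on $h$ modulo $F^j$. We may therefore find $h$ by iteration, starting from $1$.

Suppose that an approximation $h$ lies in $1+pF^1B\{y\}$. Then $bu'h\equiv u\pmod p$, so the numerator above is divisible by $pm_a$. For $r\ge1$, the coefficient of $z^r$ in $(1+pmz)^{1/m}$ is
$$\frac{p^r}{r!}\prod_{0\le i<r}(1-im)\ \in\ p\mathbb Z .$$
So the next approximation also lies in $1+pF^1B\{y\}$. The linear term can be read off from the equation. ∎

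**4.3. Definition.** Let $Q=E_0\{y\}$, where $y=y(v,u_1)$. Give $(E_0)_{\mathbb Q}\{v\}$ the coaction of $E_*$, with each $s_a$ primitive.

We have $\eta_R(v)=b\,\eta_L(v)$ for a unit $b\in\Gamma$. Since $v_1=u_1v$ is invariant modulo $p$, Lemma 4.2 applies over $\Gamma$. It shows that $Q$ is closed under the coaction. More precisely, each $Q_w/F^j$ is a dualizable comodule, the products are comodule maps, and $\mathrm{gr}\,Q\cong\big(\bigoplus_iL^i\big)[\mathbf s]$.

Define a graded ring $A$ by
$$A_w=\lim_j\mathrm{Hom}_{\mathcal A}(I,\ I\otimes Q_w/F^j).$$
The product is given by composing and then multiplying in $Q$.

**4.4. Remark.** The ring $A$ is a $\mathbb Z[\mathbf s]$-algebra containing $\Lambda_0$. It has a complete multiplicative filtration $F^j$, with $F^wA_w=A_w$. As each $I\otimes L^i$ is injective, we have
$$\mathrm{gr}\,A\cong\Lambda[\mathbf s].$$
Here $\Lambda_i$ has weight and filtration $i$, and the $s_a$ have filtration zero. The maps $A_w\to A_w/F^{w+1}=\Lambda_w$ define a ring surjection $A\to\Lambda$.

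We will detect this deformation at height one.

**4.5. Notation.** The map $E_0\to\mathbb Z$ with $u_1\mapsto1$ and $u_i\mapsto0$ for $1<i<n$ defines a Landweber exact theory $K$ of height one, with $K_*=\mathbb Z[v^{\pm1}]$. Let $x^*\colon\mathcal A\to\mathrm{Mod}_{\mathbb Z}$ be the associated exact functor, with right adjoint $x_*$. The comodule
$$I_1=x_*(\mathbb Z/p^\infty)=E_0(K/p^\infty)$$
is countable and injective. Write $I_1=eI$ for an idempotent $e\in\Lambda_0$, and put $\Omega=e\Lambda e$.

Let $G=\mathbb Z_p^\times/\mu_{p-1}$. It is topologically generated by the Adams operation $\psi$ with $\psi(v)=qv$, where $q=(1+p)^{p-1}$.

**4.6. Lemma.** *We have $\Omega_0=\mathbb Z_p[[G]]$ and $\Omega=\Omega_0[v^{\pm1}]$, with $\psi v=qv\psi$. The ring $eAe$ contains $\Omega_0$ and a unit $y$ lifting $v$. The scalars $\mathbb Z_p$ are central in $eAe$, and $eAe/p$ is commutative. Finally, $\psi y\psi^{-1}=qyh$, where*
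$$h=1+p\sum_ac_as_ay^{m_a}+p\cdot(\text{terms of degree}\ge2\text{ in }\mathbf s)\ \in\ \mathbb Z\{y\}$$
*and each $c_a$ is a unit of $\mathbb Z$.*

*Proof.* The group $x^*I_1=K_0K/p^\infty$ consists of the locally constant functions $G\to\mathbb Z/p^\infty$. For dualizable $M$, the projection formula and adjunction therefore give
$$\mathrm{Hom}(I_1,I_1\otimes M)\cong x^*M\otimes\mathbb Z_p[[G]].$$
Conjugation by $\psi$ acts on $x^*M$ by the Adams operation. Thus $\Omega$ and $eAe$ are the completed skew group rings of $G$ over $\mathbb Z_p[v^{\pm1}]$ and $\mathbb Z_p\{y\}$.

Now apply Lemma 4.2 with $b=q$ and $u=u'=1$. It shows that $G$ acts trivially on $\mathbb Z_p\{y\}/p$. It also gives the formula for $h$, because $q^{m_a}-1$ has valuation $a+1$. ∎

## 5. Realizing the deformation

In this section we turn $A$ into a family of forms of $\Lambda$.

**5.1. Notation.** Let $\mathcal B$ be the monoidal $\infty$-category of $\mathbb Z$-bimodule spectra. Its algebras are the ring spectra under $\mathbb Z$. Put
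$$C(M)=\mathrm{Hom}_{\mathcal B}(\mathbb Z,M),\qquad Z=C(\mathbb Z).$$
Then $Z$ is an $\mathbb E_2$-ring, the topological Hochschild cohomology of $\mathbb Z$.

For an algebra $R$ in $\mathcal B$, the spectrum $C(R)$ is the endomorphism ring of $R$ as a $(\mathbb Z,R)$-bimodule. The image of $\pi_*Z$ in $\pi_*C(R)$ is central. We filter $\pi_*C(R)$ multiplicatively, taking $\mathrm{Fil}^r\pi_tC(R)$ to be the image of $\pi_tC(\tau_{\ge t+r}R)$.

The additive part of the next result is Bökstedt's calculation. The products are computed in [FP] in terms of Mac Lane cohomology; see [PW] for the comparison.

**5.2. Theorem** (Bökstedt, Franjou–Pirashvili). *The ring $\pi_*Z$ is concentrated in even nonpositive degrees. For $k\geq0$, the group $\pi_{-2k}Z$ is isomorphic to $\mathbb Z/k\mathbb Z$, with generators $\gamma_k$ satisfying $\gamma_j\gamma_k=\binom{j+k}{j}\gamma_{j+k}$.*

We put $\delta_i=\gamma_{(p-1)i}\in\pi_{-Ni}Z$. We write $\mathbb S[\mathbf s]$ for the spherical monoid ring on the $s_a$, graded by weight and placed in filtration zero.

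**5.3. Proposition.** *There is a filtered graded $\mathbb S[\mathbf s]$-algebra $\tilde A$, connective in each weight and filtration, with $\tilde A\otimes\mathbb Z\simeq A$ as filtered graded $\mathbb Z[\mathbf s]$-algebras.*

*Proof.* We lift $A$ along the Postnikov tower of $\mathbb S$. Connective modules satisfy patching along square-zero extensions, and converge along Postnikov towers [SAG, §§16.2 and 19.2]. It therefore suffices to show that the successive obstructions vanish.

The obstruction to lifting from $\tau_{\le i-1}\mathbb S$ to $\tau_{\le i}\mathbb S$ lies in
$$HH^{i+3}\big(A/\mathbb Z[\mathbf s],\ A\otimes^{\mathbb L}\pi_i\mathbb S\big),$$
computed in filtered graded objects. The group $\pi_i\mathbb S$ is finite, and it vanishes for $0<i<2p-3$. So we need only show that $HH^j(A/\mathbb Z[\mathbf s],A)=0$ for $j\ge N+2$.

Since $A$ is complete, its Hochschild complex is the limit of a tower whose layers are computed from $\mathrm{gr}\,A=\Lambda[\mathbf s]$. Each layer is a finite sum of graded Hochschild complexes of $\Lambda$ over $\mathbb Z$, with coefficients in a weight shift $\Lambda(i)$. The skew Laurent ring $\Lambda$ has the bimodule resolution
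$$0\to\Lambda\otimes_{\Lambda_0}\Lambda_1\otimes_{\Lambda_0}\Lambda\to\Lambda\otimes_{\Lambda_0}\Lambda\to\Lambda\to0 .$$
Hence each of these complexes is the fibre of a map between two copies of the Hochschild complex of $\Lambda_0$ with coefficients in $\Lambda_i$. By Proposition 3.1, the layers have no cohomology in degrees $\ge N+1$. Their limit has none in degrees $\geq N+2$. ∎

**5.4. Theorem.** *For each subset $S\subset\{2,3,\dots\}$ there is a form $R_S$ of $\Lambda$ under $\mathbb Z$, together with a ring map $\rho\colon A\to\pi_*C(R_S)$, such that:*

(a) *$\rho$ lifts the surjection $A\to\Lambda$;*

(b) *$\rho(F^jA_w)\subset\mathrm{Fil}^{N(j-w)}\pi_{Nw}C(R_S)$;*

(c) *$\rho(s_a)=\delta_{m_a}$ for $a\in S$, and $\rho(s_a)=0$ otherwise.*

*Proof.* The shearing functor $\mathrm{sh}(M)=\bigoplus_w\Sigma^{Nw}M_w$ from graded spectra to spectra is $\mathbb E_2$-monoidal [Lur]. Since $\pi_*Z$ is even, Lemma A.2 gives an $\mathbb E_2$-map $\mathrm{sh}\,\mathbb S[\mathbf s]\to Z$ taking the values in (c). We obtain a monoidal colimit-preserving functor
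$$\Phi\colon\ \mathrm{Mod}^{gr}_{\mathbb S[\mathbf s]}\longrightarrow\mathrm{Mod}_{\mathrm{sh}\,\mathbb S[\mathbf s]}\longrightarrow\mathrm{Mod}_Z\longrightarrow\mathcal B .$$
It sends the free module on a generator of weight $w$ to $\Sigma^{Nw}\mathbb Z$. Let $R^\bullet$ be the completion of the filtered algebra $\Phi(\tilde A)$, and put $R_S=\operatorname{colim}_{j\to-\infty}R^j$.

We compute the associated graded. Let $M_j$ be the weight $j$ part of $\mathrm{gr}^j\tilde A$. It is a connective spectrum with $M_j\otimes\mathbb Z\simeq\Lambda_j$. The map $M_j\otimes\mathbb S[\mathbf s]\to\mathrm{gr}^j\tilde A$ is a homology isomorphism of connective spectra in each weight, and so it is an equivalence. Therefore
$$\mathrm{gr}^jR^\bullet\simeq\Sigma^{Nj}M_j\otimes\mathbb Z\simeq\Sigma^{Nj}\Lambda_j .$$
By completeness, $R^j=\tau_{\ge Nj}R_S$. In particular, $\pi_*R_S\cong\Lambda$ additively.

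The right adjoint of $\Phi$ is lax monoidal. By the Hurewicz theorem, the unit of the adjunction gives multiplicative maps
$$F^jA_w=\pi_0F^j\tilde A_w\longrightarrow\pi_{Nw}C(\tau_{\ge Nj}R_S).$$
These define $\rho$, and (a)–(c) hold by construction. The composite $A\to\pi_*R_S$ is a surjective ring map, so the product on $\pi_*R_S$ is that of $\Lambda$. ∎

## 6. Counting the models

Let $\mathcal C_S$ be the model associated to $R_S$ by Proposition 2.8. Let $O_S$ be the endomorphism ring spectrum of its object $eR_S$, so that $\pi_*O_S=\Omega$. We first show that $O_S$ determines $S$.

**6.1. Lemma.** *Up to homotopy there is exactly one ring map $\mathbb Z\to O_S$. Consequently, the filtered $\pi_*Z$-algebra $C_S=\pi_*C(O_S)$ depends only on the ring spectrum $O_S$. We have*
$$\mathrm{gr}^rC_S\cong\pi_{-r}Z\otimes\Omega,$$
*and $\rho$ restricts to a ring map $eAe\to C_S$.*

*Proof.* The idempotent $\rho(e)$ splits a $(\mathbb Z,R_S)$-bimodule off $R_S$, with underlying module $eR_S$. This gives a ring map $\mathbb Z\to O_S$ for which $C_S=\rho(e)\,\pi_*C(R_S)\,\rho(e)$.

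As $\Omega$ is torsion-free, the groups $THH^r(\mathbb Z,\pi_tO_S)=\pi_{-r}Z\otimes\pi_tO_S$ vanish unless $r$ and $t$ are both even. The spectral sequence from these groups to $C_S$ therefore collapses. The obstructions to a homotopy between two ring maps $\mathbb Z\to O_S$ lie in the groups $THH^{t+1}(\mathbb Z,\pi_tO_S)$, which are zero. ∎

**6.2. Notation.** Fix $a\ge2$ and put $m=p^a$. Let $\bar C$ be the part of $C_S/\mathrm{Fil}^{Nm+1}$ in degrees divisible by $N$. We omit $\rho$ from the notation. By Lemma 6.1, each element of $\bar C$ of degree $Nw$ is uniquely a sum
$$\sum_{i=0}^m f_i\,\delta_i\,y^{w+i},\qquad f_i\in\Omega_0/i\Omega_0 .$$
By Lemma 4.6, $\bar C/p$ is commutative. Let $\mathcal J$ be the nilpotent ideal of $\bar C_0$ defined by $f_0=0$. Let $U$ be the group of homogeneous units of $\bar C$.

Let $\sigma$ be the automorphism $f\mapsto vfv^{-1}$ of $\Omega_0$, so that $\sigma(\psi)=q^{-1}\psi$. Define
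$$\lambda\colon\Omega_0\to(\mathbb Z/p^2)[G/G^p]\to\mathbb Z/p^2$$
by taking the coefficient of the identity element. Since $q^p\equiv1\pmod{p^2}$, we have $\lambda\sigma=\lambda$ and $\sigma^m\equiv\mathrm{id}\pmod{p^2}$. Finally, define $\tau\colon\bar C_0\to\mathbb Z/p^2$ by
$$\tau\Big(\sum_i f_i\delta_iy^i\Big)=\lambda(f_m).$$

**6.3. Remark.** The base $p$ digits of $(p-1)m$ have sum $p-1$. Those of any positive multiple of $p-1$ have sum at least $p-1$. Legendre's formula and Theorem 5.2 then show that a product of $r$ classes $\delta_i$, with positive indices adding up to $m$, is divisible by $p^{r-1}$.

Now let $i_1,\dots,i_r>0$, and let $c\in\bar C$ have degree $N(i_1+\dots+i_r)$. Expanding $c$ as in Notation 6.2, we find that
$$\tau(\delta_{i_1}\cdots\delta_{i_r}c)\ \text{ is divisible by }\
\begin{cases}p^{r-1}&\text{if } i_1+\dots+i_r=m,\\ p^r&\text{otherwise.}\end{cases}$$

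**6.4. Lemma.** *The formula $\chi(1+z)=\tau(z-z^2/2)$ defines a homomorphism $\chi\colon1+\mathcal J\to\mathbb Z/p^2$ that is invariant under conjugation by $U$.*

*Proof.* Every element of $\mathcal J$ is a sum of terms $\delta_ic$ with $i>0$. Remark 6.3 gives $\tau(\mathcal J^3)=0$. The $\delta_i$ are central and $\bar C/p$ is commutative, so the same remark gives $\tau(zz')=\tau(z'z)$ for $z,z'\in\mathcal J$. These two facts imply that $\chi$ is a homomorphism.

It remains to check that $\tau(\delta_igcg^{-1})=\tau(\delta_ic)$ for $g\in U$ and $0<i\le m$. For $i<m$ this follows from Remark 6.3, because $gcg^{-1}-c$ is divisible by $p$.

For $i=m$, only the images of $c$ and $g$ in $\Omega$ matter. Write these as $fv^m$ and $f'v^j$. Conjugation replaces $f$ by $f'\sigma^j(f)\sigma^m(f')^{-1}$. This is congruent to $\sigma^j(f)$ modulo $p^2$, so the value of $\lambda$ does not change. ∎

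**6.5. Proposition.** *If $O_S\simeq O_{S'}$ as ring spectra, then $S=S'$.*

*Proof.* Let $h_S(y)$ be the result of making the substitution of Theorem 5.4(c) in the series $h$ of Lemma 4.6. Thus $y^{-1}\psi y\psi^{-1}=q\,h_S(y)$ in $C_S$.

By Lemma 6.1 there is an isomorphism $C_S\cong C_{S'}$ of filtered $\pi_*Z$-algebras. Fix $a\geq2$, and work in the ring $\bar C$ formed from $C_{S'}$. The images $\psi_1,y_1\in U$ of $\psi,y\in C_S$ satisfy
$$y_1^{-1}\psi_1y_1\psi_1^{-1}=q\,h_S(y_1).$$

In $\Omega$ these elements become $f'\psi$ and $fv$, for units $f,f'\in\Omega_0$. The relation forces $\sigma(f')=f'$. Viewed as a power series in $\psi-1$, the element $f'$ then takes the same value at all the points $\psi=q^i$. By Weierstrass preparation it is a constant in $\mathbb Z_p$.

Thus $\psi_1$ and $y_1$ differ from $f'\psi$ and $fy$ by elements of $1+\mathcal J$. By Lemma 6.4, these factors do not change the value of $\chi$ on $q^{-1}$ times the commutator. As $f'$ is central and $f$ commutes with $\psi$, the commutator of $f'\psi$ and $fy$ is $q\,h_{S'}(y)$. We conclude that
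$$\chi(h_S(y_1))=\chi(h_{S'}(y)).$$

We now evaluate the left side using Remark 6.3. The element $z=h_S(y_1)-1$ lies in $p\mathcal J$, so $\tau(z^2)=0$. The terms of $z$ containing two or more classes $\delta_i$ contribute nothing to $\tau(z)$. Neither do the terms $pc_b\delta_{m_b}y_1^{m_b}$ with $b\ne a$. Since $\sigma\equiv\mathrm{id}\pmod p$, we are left with
$$\chi(h_S(y_1))=\begin{cases}pc_a\lambda(f^m)&\text{if }a\in S,\\0&\text{if }a\notin S.\end{cases}$$
The image of $f^m$ in $\mathbb F_p[G/G^p]$ is a nonzero scalar, so $\lambda(f^m)$ is a unit. Hence $\chi(h_S(y_1))\neq0$ exactly when $a\in S$. In the same way, $\chi(h_{S'}(y))\ne0$ exactly when $a\in S'$. As $a$ was arbitrary, $S=S'$. ∎

To pass from ring spectra to categories, we need to recognize the object $eR_S$. It corresponds to $K/p^\infty$ in $h\mathrm{Sp}_n$.

**6.6. Lemma.** *A triangulated autoequivalence of $h\mathrm{Sp}_n$ that fixes $L_n\mathbb S$ also fixes $K/p^\infty$, up to isomorphism.*

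*Proof.* Let $Y$ be the image of $K/p^\infty$. Then $\pi_tY$ is $\mathbb Z/p^\infty$ when $N\mid t$, and is zero otherwise.

The thick subcategories of compact objects of $\mathrm{Sp}_n$ form a finite chain, indexed by type [HS, Theorem 6.9]. An autoequivalence preserves each of them. So $Y$ receives no nonzero maps from compact objects of type at least two. It is therefore $E(1)$-local [HS, Corollary 6.10].

The groups $M_t=K_tY$ are discrete $p$-torsion $G$-modules. The Adams spectral sequence reduces to exact sequences
$$0\to H^1(G,M_{t+1})\to\pi_tY\to H^0(G,M_t)\to0 .$$
A nonzero discrete $p$-torsion $G$-module has nonzero invariants, so $M_t=0$ unless $N\mid t$. It follows that $H^0(G,M_0)=\mathbb Z/p^\infty$ and $H^1(G,M_0)=0$.

Thus $\psi-1$ acts injectively on the Pontryagin dual of $M_0$, with cokernel $\mathbb Z_p$. By Nakayama's lemma, this dual is free of rank one over $\mathbb Z_p[[G]]$. Hence $K_*Y\cong K_*(K/p^\infty)$. This comodule is injective, so the isomorphism is realized by an equivalence $Y\simeq K/p^\infty$. ∎

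**6.7. Theorem.** *There are exactly $2^{\aleph_0}$ equivalence classes of models of $h\mathrm{Sp}_n$.*

*Proof.* Let $X_S\in\mathcal C_S$ correspond to $L_n\mathbb S$. Suppose that an equivalence $\mathcal C_S\simeq\mathcal C_{S'}$ takes $X_S$ to $X_{S'}$. By Lemma 6.6 it takes $eR_S$ to $eR_{S'}$. Then $O_S\simeq O_{S'}$, and $S=S'$ by Proposition 6.5. So the pairs $(\mathcal C_S,X_S)$ are pairwise inequivalent.

The groups $\pi_*L_n\mathbb S$ are countable, by the Adams spectral sequence and its vanishing line. Every model therefore has only countably many compact objects, up to equivalence. It follows that a given model is equivalent to $\mathcal C_S$ for at most countably many $S$. As there are $2^{\aleph_0}$ subsets $S$, there are at least $2^{\aleph_0}$ models.

Conversely, each model is the module category of a ring spectrum with countable homotopy groups. Such a ring spectrum is built from countably many $\mathbb E_1$-cells, with countably many choices of attaching map for each. There are at most $2^{\aleph_0}$ such ring spectra. ∎

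## Appendix A. Two facts from higher algebra

The following statements are variants of known ones. We include the arguments in the form used above.

**A.1. Lemma.** *Let $\mathcal C$ and $\mathcal C'$ be stable $\infty$-categories. An equivalence $h_2\mathcal C\simeq h_2\mathcal C'$ induces a triangulated equivalence $h\mathcal C\simeq h\mathcal C'$.*

*Proof.* Consider a square in $\mathcal C$ with terminal vertex $Y$. By the Yoneda lemma in $h\mathcal C$, it is a pushout if and only if the following holds for every $W$: the set $[Y,W]$ maps bijectively to $\pi_0$ of the homotopy pullback of the other three mapping spaces into $W$. This condition involves only the fundamental groupoids of the mapping spaces. So $h_2\mathcal C$ detects pushouts, and it clearly detects zero objects.

The suspension functor and the distinguished triangles are defined by diagrams of shapes $(\Delta^1)^2$, $(\Delta^1)^3$ and $\Delta^1\times\Delta^2$, in which specified vertices are zero and specified squares are pushouts [HA, §1.1.2]. These shapes have dimension at most three, so every such diagram in $h_2\mathcal C$ lifts to $\mathcal C$. Hence $h_2\mathcal C$ determines the triangulation. ∎

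For the one-variable case of the next lemma, see [Lur] and [ABM, §3].

**A.2. Lemma.** *Let $Z$ be an $\mathbb E_2$-ring with even homotopy groups, and let $\theta_a\in\pi_{-Nm_a}Z$ for $a\ge2$. There is an $\mathbb E_2$-map $\mathrm{sh}\,\mathbb S[\mathbf s]\to Z$ taking each $s_a$ to $\theta_a$.*

*Proof.* The homology of the twofold bar construction of $\mathbb S[\mathbf s]$ is a divided power algebra on the double suspensions of the $s_a$. It is free and concentrated in even degrees. By the Hurewicz theorem for $\mathbb E_2$-algebras [GKR, §11], $\mathbb S[\mathbf s]$ is obtained from the free graded $\mathbb E_2$-algebra on the $s_a$ by attaching cells of even dimension.

Shearing preserves this cell structure and the parity of the cells. The obstructions to extending the given map from the free algebra therefore lie in odd homotopy groups of $Z$, which vanish. ∎
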